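\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{sthm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\bc}{{\mathbb C}}
\newcommand{\br}{{\mathbb R}}
\newcommand{\bq}{{\mathbb Q}}
\newcommand{\bz}{{\mathbb Z}}
\newcommand{\bb}{{\mathbb B}}
\newcommand{\bp}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fS}{{\mathfrak S}}
\newenvironment{pf}{\begin{trivlist}\item[]{\bf Proof:\ }}
{\mbox{}\hfill\rule{.08in}{.08in}\end{trivlist}}

\begin{document}
\title[Ball quotients in dimension four]
{Surface group quotients and non geodesic immersions in complex hyperbolic dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a cocompact arithmetic lattice of $PU(4,1)$ maps onto a surface group of genus at least $2$. The corresponding ball quotient fibers over a curve, a phenomenon known so far up to complex dimension $3$. We also show that a finite cover of this fourfold receives a holomorphic immersion from a compact $2$-dimensional ball quotient which is not totally geodesic. Thus a rigidity theorem of H.-D. Cao and N. Mok is sharp for surfaces, and the immersion form of a question of Y.-T. Siu has a negative answer.
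\end{abstract}

\maketitle

\section{Introduction}

Surface groups have an abundance of linear representations, and few of them resist deformation. A precise statement is the following.

\begin{thm}
\label{KP}
{\em (I. Kim, P. Pansu, \cite{KP}).} Let $G$ be a classical simple real Lie group. Every homomorphism from a surface group of genus $\geq 2\dim(G)^2$ to $G$ is a limit of Zariski dense ones, except for maximal representations in Hermitian groups which are not of tube type.
\end{thm}

A hyperbolic surface is a quotient of the unit ball of $\bc$. Both the rule and its exception raise a question about compact quotients of the unit ball $\bb^n\subset\bc^n$. The rule provides representations for every group which maps onto a surface group.

\begin{defi}
A group is {\em large} if a subgroup of finite index maps onto a non abelian free group or, equivalently, onto a surface group of genus $\geq 2$.
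\end{defi}

Among lattices of simple Lie groups, property (T) leaves only the real and complex hyperbolic ones as candidates. Large real hyperbolic lattices exist in every dimension, \cite{Lu}. The complex case has been much harder.

\begin{thm}
{\em (R. Livn\'e, \cite{Li}, M. Deraux, \cite{De}).} For $n=2$ and $n=3$, some compact quotient of $\bb^n$ maps holomorphically onto a curve of genus $\geq 2$. In particular its fundamental group is large.
\end{thm}

These maps forget points in the moduli spaces of Deligne and Mostow. In every dimension, D. Kazhdan, \cite{Ka}, and G. Shimura, \cite{Sh}, found lattices with infinite abelian quotients. But, to our knowledge, no cocompact lattice of $PU(n,1)$ with $n\geq4$ was known to be large. The introduction of \cite{KKP} stresses how little is understood about representations in that range.

The exception in Theorem \ref{KP} goes back to Toledo's theorem, which forces a maximal surface group in $PU(m,1)$ to preserve a complex geodesic. For domains of higher dimension, one expected holomorphy to suffice. Y.-T. Siu, \cite{Siu}, asked whether holomorphic embeddings between compact ball quotients of dimensions $\geq 2$ are always totally geodesic. The main positive result applies to all immersions.

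\begin{thm}
\label{CM}
{\em (H.-D. Cao, N. Mok, \cite{CM}).} A holomorphic immersion from a compact quotient of $\bb^n$ to a compact quotient of $\bb^m$ is totally geodesic if $m\leq 2n-1$.
\end{thm}

\subsection{Results}

Let $\zeta=e^{2\pi i/5}$ and $\varphi=(1+\sqrt5)/2$. Let $\Gamma\subset PU(4,1)$ be the projective unitary group of the Hermitian form
$$
-\varphi^{-1}|x_0|^2+|x_1|^2+|x_2|^2+|x_3|^2+|x_4|^2
$$
over $\bz[\zeta]$. It is a cocompact lattice.

\begin{sthm}
\label{fibration}
There is a torsion free subgroup $\Gamma'\subset\Gamma$ of finite index such that $Y=\bb^4/\Gamma'$ maps holomorphically, with connected fibers, onto a curve of genus $\geq 2$. In particular $\Gamma$ is large.
\end{sthm}

\begin{cor}
\label{all}
Let $n\leq 4$. Every arithmetic lattice of $PU(n,1)$ defined by a Hermitian form over $\bq(\zeta)$ is large. For $n=3$, these lattices fall into infinitely many commensurability classes.
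\end{cor}

Thus these lattices share, up to finite index, the flexibility of surface groups. Given a connected semisimple real algebraic group, they have subgroups of finite index with Zariski dense representations in it which move in families of arbitrarily large dimension.

\begin{sthm}
\label{immersion}
There are a compact manifold $X$ covered by $\bb^2$, a finite cover $Y'$ of $Y$, and a holomorphic immersion $X\to Y'$ whose image is not totally geodesic.
\end{sthm}

By Theorem \ref{CM}, the dimension of $Y'$ is the least possible. We do not claim that the immersion is injective, so Siu's question remains open in its literal form.

\begin{qu}
Can the immersion in Theorem \ref{immersion} be replaced with an embedding? Does $PU(n,1)$ contain large lattices for $n\geq5$?
\end{qu}

\subsection{Scheme of proof}

Theorem \ref{fibration} rests on two properties of the divisor $M\subset Y$ formed by the mirrors of the reflections of order $10$ in $\Gamma$.
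\begin{itemize}
\item Its self-intersection is nonnegative. We derive this from the tiling of the hyperbolic plane by equilateral triangles of angle $\pi/5$, by an induction on dimension which ends exactly at $4$.
\item A nonzero holomorphic $1$-form restricts to zero on $M$. It is the gradient of a theta function. The idea of getting $1$-forms from theta functions is Shimura's, \cite{Sh}.
\end{itemize}
The Hodge index theorem then yields the fibration, much as in \cite{To}.

For Theorem \ref{immersion}, we map a Deligne--Mostow threefold to $\bb^4$, equivariantly with respect to a Jones representation. This map has critical points, but its kernels are tangent to totally geodesic curves. A congruence modulo $2$ selects totally geodesic surfaces which are tangent to none of them. The closest earlier work is that of B. Deroin and P. Eyssidieux, \cite{DE}. They used quantum representations over $\bq(\zeta)$ to construct maps to ball quotients, and answered a companion question of Siu on surjective maps.

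\subsection{Plan of the paper}

Section \ref{mirrors} estimates the self-intersection of $M$ and section \ref{theta} constructs the $1$-form. Theorem \ref{fibration} and Corollary \ref{all} are proved in section \ref{proof1}. Section \ref{six} introduces a period map for six points on a line, and section \ref{threefold} studies it on the threefold. Theorem \ref{immersion} is proved in section \ref{proof2}.

\section{Mirrors}
\label{mirrors}

\subsection{Roots}

Put $K=\bq(\zeta)$ and $\cO=\bz[\zeta]$. For $n\geq0$, let $\Lambda_n$ be the free $\cO$-module with orthogonal basis $e_0,\ldots,e_n$, where $\langle e_0,e_0\rangle=-\varphi^{-1}$ and $\langle e_j,e_j\rangle=1$ for $j\geq1$. It is unimodular. Let $V_1$ and $V_2$ be its complexifications under $\zeta\mapsto\zeta$ and $\zeta\mapsto\zeta^2$. Then $V_1$ has signature $(n,1)$ and $V_2$ is positive definite. Hence $U(\Lambda_n)$ acts properly and cocompactly on the ball $\bb^n$ of negative lines in $V_1$.

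\begin{defi}
A {\em root} is a vector $r\in\Lambda_n$ with $\langle r,r\rangle=1$. Its {\em mirror} is the hypersurface of $\bb^n$ defined by $r^\perp$.
\end{defi}

Since $\Lambda_n=\cO r\oplus r^\perp$, the complex reflections of order dividing $10$ in this mirror belong to $U(\Lambda_n)$.

\begin{lemma}
\label{orth}
If two distinct mirrors meet, their roots are orthogonal.
\end{lemma}

\begin{pf}
The roots $r$, $r'$ span a positive definite plane in $V_1$ and in $V_2$. So every conjugate of the algebraic integer $\langle r,r'\rangle$ has modulus $<1$.
\end{pf}

\begin{lemma}
\label{complement}
Let $n\geq2$. For every root $r$, the lattice $r^\perp$ is isometric to $\Lambda_{n-1}$. Therefore $U(\Lambda_n)$ is transitive on roots.
\end{lemma}

\begin{pf}
By Witt's theorem, $r^\perp$ and $\Lambda_{n-1}$ can be viewed as unimodular lattices in the same Hermitian space. The extension $K/\bq(\sqrt5)$ is unramified at $2$, so they are isometric at every prime, and have local orthogonal bases, \cite{Ja}. In particular every local unit of relative norm $1$ is the determinant of a local automorphism.

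The space is indefinite of rank $\geq2$, so strong approximation holds for its special unitary group. It follows that the classes in the genus correspond to finite id\`eles of relative norm $1$, modulo global elements and local units of relative norm $1$ (see \cite{Sh2}). The ideal of such an id\`ele has the form $\mathfrak b/\bar{\mathfrak b}$, and $\mathfrak b$ is principal since $K$ has class number one. So there is one class.
\end{pf}

\subsection{Self-intersection}

Let $X_n$ be the quotient of $\bb^n$ by a torsion free subgroup of finite index of $PU(\Lambda_n)$. The mirrors project to a reduced divisor $M_n\subset X_n$, with normal crossings by Lemma \ref{orth}. Let $h$ be the K\"ahler class such that $(n+1)h$ is the canonical class of $X_n$. It restricts to the class of the same name on totally geodesic submanifolds. The ratio
$$
a_n=\frac{M_n\cdot h^{n-1}}{h^n}
$$
does not depend on the subgroup.

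\begin{lemma}
\label{tiling}
$a_1\geq3$.
\end{lemma}

\begin{pf}
Give $\bb^1$ curvature $-1$. The vectors $r=e_1$ and $r'=\varphi(e_0+e_1)$ are roots. Their mirrors are points at a distance $d$ given by
$$
\cosh(d/2)=|\langle r,r'\rangle|=\varphi=\frac{\cos(\pi/3)}{\sin(\pi/10)} .
$$
Hence they are adjacent vertices of a tiling by equilateral triangles of angle $\pi/5$. The rotations of order $10$ about them belong to $PU(\Lambda_1)$. They generate a group which preserves the tiling and is transitive on its vertices. So this group has finite index, and all vertices are mirrors. The area per vertex is $\frac{10}{3}\cdot\frac{2\pi}{5}=\frac{4\pi}{3}$, and the degree of $h$ is the area divided by $4\pi$.
\end{pf}

\begin{prop}
\label{square}
On $X_4$, one has $M_4^2\cdot h^2\geq0$.
\end{prop}

\begin{pf}
Let $n\geq2$. By Lemma \ref{complement}, each component of the normalization of $M_n$ is a manifold of the form $X_{n-1}$. By adjunction, its normal bundle has class $nh-(n+1)h=-h$. By Lemma \ref{orth}, the other branches of $M_n$ cut out exactly $M_{n-1}$ on it. So the class of $M_n$ pulls back to $M_{n-1}-h$, and
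\begin{equation}
\label{self}
M_n^2\cdot h^{n-2}=(a_{n-1}-1)\,M_n\cdot h^{n-1}.
\end{equation}
The Hodge index theorem gives $(M_n^2\cdot h^{n-2})\,h^n\leq(M_n\cdot h^{n-1})^2$. With (\ref{self}), this reads $a_n\geq a_{n-1}-1$. Lemma \ref{tiling} now yields $a_2\geq2$ and $a_3\geq1$. Apply (\ref{self}) with $n=4$.
\end{pf}

\section{A holomorphic $1$-form}
\label{theta}

\subsection{Abelian varieties}

Choose a purely imaginary generator $\delta$ of the inverse different of $K$ such that $i\delta>0$ in both embeddings. This is possible because the units of $\bz[\varphi]$ take all signs. The form $\mathrm{Tr}_{K/\bq}(\delta\langle x,y\rangle)$ on $\Lambda_n$ is alternating and unimodular.

For $z\in\bb^n$, give $\Lambda_n\otimes_\bz\br=z\oplus z^\perp\oplus V_2$ the complex structure $(-i,i,i)$. The quotient by $\Lambda_n$ is a principally polarized abelian variety $A_z$ of dimension $g=2n+2$. Its Lie algebra is the quotient of
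$$
\Lambda_n\otimes_\bz\bc=V_1\oplus V_1^*\oplus V_2\oplus V_2^*
$$
by $z\oplus\mathrm{ann}(z)\oplus V_2^*$, so $A_z$ depends holomorphically on $z$. Let $L$ be the tautological line bundle on $\bb^n$. Then
$$
\mathrm{Lie}(A_z)=W\oplus W'\oplus V_2,\qquad W=V_1/L,\qquad W'=L^{-1},
$$
and $\zeta$ acts on the three summands by $\zeta$, $\zeta^{-1}$ and $\zeta^2$. We record two consequences.
\begin{enumerate}
\item[(A1)] The tangent bundle of $\bb^n$ is $W\otimes W'$. The differential of the map to Siegel space is a nonzero multiple of the inclusion of $W\otimes W'$ in $S^2\mathrm{Lie}(A_z)$.
\item[(A2)] $\det\mathrm{Lie}(A_z)^*\cong L^2$. This isomorphism is $U(\Lambda_n)$-equivariant up to determinants of elements of $U(\Lambda_n)$, which are roots of unity.
\end{enumerate}

\subsection{Theta functions}

Let $\theta(u,\tau)$ be a Riemann theta function with half integral characteristic. We use two classical facts, \cite{Ig}.
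\begin{enumerate}
\item[(T1)] If $\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in Sp(2g,\bz)$ preserves the characteristic, then
$$
\theta({}^t(C\tau+D)^{-1}u,\gamma\tau)=\kappa\det(C\tau+D)^{1/2}e^{p(u)}\theta(u,\tau),
$$
where $\kappa^8=1$ and $p$ is a quadratic form. A change of symplectic basis has an effect of the same shape.
\item[(T2)] The derivative of $\theta$ along a symmetric matrix $\dot\tau$ is $\frac{1}{4\pi i}\sum\dot\tau_{jk}\partial_j\partial_k\theta$.
\end{enumerate}

Characteristics, or symmetric theta divisors, form an affine space under $\Lambda_n/2\Lambda_n$. Since $1-\zeta$ is invertible modulo $2$, exactly one of them is fixed by $\zeta$. By uniqueness it is fixed by $U(\Lambda_n)$, and it is compatible with orthogonal sums. Let $\theta_n(u,z)$ be the corresponding theta function of $A_z$.

At $z=\bc e_0$, the variety $A_z$ is a product of $n+1$ principally polarized surfaces with an automorphism of order $5$. Each of them is therefore the Jacobian $J$ of the curve $y^2=x^5-1$. Use the coordinates $\alpha=\int dx/y$ and $\beta=\int x\,dx/y$ on $J$. The automorphism $x\mapsto\zeta^jx$ multiplies them by $\zeta^j$ and $\zeta^{2j}$. Comparing eigenvalues, we find:
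\begin{itemize}
\item on the factors $e_1,\ldots,e_n$, $j=1$, and the $\alpha$-axis lies in $W$;
\item on the factor $e_0$, $j=2$, and the $\beta$-axis is $W'$.
\end{itemize}
The invariant theta divisor of $J$ is the curve itself, with its point at infinity at the origin. Setting $x=t^{-2}$, it is parametrized by
$$
\alpha=-\tfrac23t^3+\cdots,\qquad \beta=-2t+\cdots .
$$
So its theta function $\vartheta$ has the following properties: $\vartheta(0)=0$, $d\vartheta(0)$ is a nonzero multiple of $d\alpha$, and $\vartheta(0,\beta)$ vanishes to order exactly $3$.

\begin{lemma}
\label{order}
Let $0\leq n\leq3$. For generic $z\in\bb^n$, the restriction of $\theta_n(\cdot,z)$ to the line $W'$ vanishes at the origin to order exactly $3-n$.
\end{lemma}

\begin{pf}
By (T1), $\theta_n(\zeta u,z)=\kappa'e^{p(u)}\theta_n(u,z)$, where $\kappa'$ is a root of unity, hence independent of $z$. At $z=\bc e_0$ the lowest term of $\theta_n$ is a multiple of $\alpha_0\cdots\alpha_n$, so $\kappa'=\zeta^{n+2}$. Thus a finite order of vanishing along $W'$ is congruent to $3-n$ modulo $5$. It suffices to find one $z$ where the order is at most $3-n$.

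The case $n=0$ has just been seen. Let $n\geq1$, and let $z$ be a generic point of the mirror $\bb^{n-1}$ of $e_n$. There $\theta_n=\theta_{n-1}\,\vartheta$, and $\theta_{n-1}$ has order $k=4-n\geq1$ along $W'$. Let $z(s)$ be a holomorphic path leaving $z$ in the normal direction, and let $v(s)$ be a holomorphic generator of $W'$ at $z(s)$. Put
$$
f(t,s)=\theta_n(tv(s),z(s)),\qquad v=v(0).
$$
Then $f(t,0)=0$. By (A1) and (T2), there are constants $c_1\neq0$ and $c_2$ such that
$$
\partial_sf(t,0)=c_1\,\partial_\alpha\vartheta(0)\,(\partial_v\theta_{n-1})(tv)+c_2\,t\,\theta_{n-1}(tv).
$$
The second term comes from the variation of $v(s)$. It has order at least $k+1$ in $t$, and the first has order exactly $k-1$. So the coefficient of $t^{k-1}$ in $f(t,s)$ is nonzero for small $s\neq0$.
\end{pf}

\begin{prop}
\label{form}
There is a nonzero holomorphic $1$-form $\omega$ on $\bb^4$ with the following properties.
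\begin{enumerate}
\item $\gamma^*\omega=\chi(\gamma)\omega$ for a character $\chi$ of $\Gamma$ of finite order.
\item The restriction of $\omega$ to every mirror is zero.
\item If $\sigma$ is the reflection which multiplies $e_4$ by $\zeta$, then $\chi(\sigma)=\zeta$.
\end{enumerate}
\end{prop}

\begin{pf}
By (A2) and since $\bb^4$ is simply connected, $L$ has a section $e$ whose square corresponds to $du_1\wedge\cdots\wedge du_g$. Put
$$
\omega=e\otimes d_u\theta_4(0,z)_{|W}.
$$
This is a section of $L\otimes W^*$, the cotangent bundle. The factor $e^{p(u)}$ in (T1) does not affect first derivatives at $0$, and the factor $\det(C\tau+D)^{1/2}$ is compensated by $e$. So each element of $\Gamma$ multiplies $\omega$ by a root of unity.

On the mirror of $e_4$ we have $\theta_4=\theta_3\,\vartheta$, so $d_u\theta_4(0,z)=\theta_3(0,z)\,d\vartheta(0)$. On $W$, the form $d\vartheta(0)$ is a nonzero multiple of $\langle\cdot,e_4\rangle$. Hence $\omega$ is conormal to this mirror. By Lemma \ref{order}, $\theta_3(0,z)\neq0$ at its generic point. This proves that $\omega\neq0$, and gives (3). Assertion (1) follows since $\Gamma$ is finitely generated, and (2) follows from Lemma \ref{complement}.
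\end{pf}

\section{Proof of Theorem \ref{fibration}}
\label{proof1}

Let $\Gamma'\subset\ker\chi$ be a torsion free normal subgroup of finite index in $\Gamma$. Let $Y=\bb^4/\Gamma'$, let $M=M_4$, and let $\tilde M$ be its normalization. The kernel $N$ of $H^1(Y,\bq)\to H^1(\tilde M,\bq)$ is a rational Hodge substructure, stable under $\sigma$. By Proposition \ref{form}, $N\otimes\bc$ contains the class of $\omega$, on which $\sigma$ acts by $\zeta$. Hence $\dim N\geq4$, and $N^{1,0}$ has a basis $\omega_1,\ldots,\omega_m$ with $m\geq2$.

Put $\eta=i\sum\omega_j\wedge\bar\omega_j$. The form $b(x,y)=x\cdot y\cdot h^2$ on $H^{1,1}(Y,\br)$ is Lorentzian. We have $b(\eta,\eta)\geq0$ because $\eta$ is semipositive, and $b(M,M)\geq0$ by Proposition \ref{square}. Both classes pair positively with $h$, so they are nonzero. Moreover $b(\eta,M)=0$, because $\eta$ pulls back to zero on $\tilde M$.

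In a Lorentzian space, two nonzero orthogonal vectors of nonnegative square are isotropic. So $b(\eta,\eta)=0$. But $b(\eta,\eta)$ is a positive multiple of $\sum_{j<k}\|\omega_j\wedge\omega_k\|_{L^2}^2$. Therefore $\omega_1\wedge\omega_2=0$. By the Castelnuovo--de Franchis theorem, \cite{Ca}, the independent forms $\omega_1$ and $\omega_2$ are pulled back by a fibration of $Y$, with connected fibers, onto a curve $C$ of genus $\geq2$. Such a fibration is onto on fundamental groups. This proves Theorem \ref{fibration}.

\subsection{Proof of Corollary \ref{all}}

Up to Galois conjugation and scaling, the lattice is defined by a Hermitian space $V'$ over $K$ of signature $(n,1)$ whose conjugate is positive definite. By Landherr's theorem, Hermitian spaces are classified by their rank, their signatures and their determinant modulo norms.

If $n=4$, scaling by a totally positive number adjusts the determinant at will, since the rank is odd. So the lattice is commensurable with a conjugate of $\Gamma$.

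If $n\leq3$, adding a suitable totally positive space to $V'$ gives $\Lambda_4\otimes K$. Thus $V'$ defines a ball $\bb^n\subset\bb^4$. Rational points are dense in $U(4,1)$, so we may move this ball until $\bb^4\to C$ is nonconstant on it. We get a nonconstant holomorphic map to $C$ from a compact quotient of $\bb^n$ in the given commensurability class. The image of its fundamental group has finite index in $\pi_1(C)$.

For $n=3$ the rank is even, so the determinant modulo norms is unchanged by scaling. Up to Galois conjugation it is an invariant of the commensurability class, and it takes infinitely many values.

\section{Six points on a line}
\label{six}

\subsection{The period map}

The products $(x_i-x_j)(x_k-x_l)(x_m-x_n)$ in six distinct variables span the $5$-dimensional irreducible representation of $\fS_6$ with diagram $(3,3)$. Let $R$ be its dual, and let $P:\bc^6\to R$ be the evaluation map, which is equivariant. The map $[P]$ is $PGL_2$-invariant. It embeds in $\bp(R)$ the moduli space of six labelled points of $\bp^1$ no three of which coincide, \cite{DO}. The closure of the image is the Segre cubic.

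Let $s_{ij}$ be the transpositions acting on $R$, and let $c=3/10$. On configurations of distinct points, let $\Phi$ be a fundamental solution of the Knizhnik--Zamolodchikov system
$$
d\Phi=c\sum_{i<j}(1-s_{ij})\frac{d(x_i-x_j)}{x_i-x_j}\,\Phi ,
$$
which is integrable, \cite{Ko}. Put $\Psi=\Phi^{-1}P$.

\begin{lemma}
\label{dunkl}
$d\Psi=-\frac15\,\Phi^{-1}dP$. Hence $[\Psi]$ defines a multivalued immersion of $\mathcal M_{0,6}$ in $\bp(R)$.
\end{lemma}

\begin{pf}
This is a computation with Dunkl operators, of the kind found in \cite{DJO}. Since $P$ is affine in each variable,
$$
\frac{P-s_{ij}P}{x_i-x_j}=\partial_iP-\partial_jP+(x_i-x_j)\partial_i\partial_jP .
$$
Sum over $j\neq i$. As $P$ is translation invariant and homogeneous of degree $3$, the result is $6\partial_iP-2\partial_iP$. So $d\Psi=(1-4c)\Phi^{-1}dP$. In particular $d[\Psi]$ and $d[P]$ have the same kernel.
\end{pf}

\subsection{Monodromy}

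Analytic continuation of $\Psi$ defines a representation of the braid group on six strands, with standard generators $T_1,\ldots,T_5$.

\begin{lemma}
\label{jones}
\begin{enumerate}
\item Each $T_i$ is semisimple with eigenvalues $1$ and $\zeta$.
\item The monodromy preserves an $\cO$-lattice $\Lambda_R$ of rank $5$ in $R$, and an $\cO$-valued Hermitian form on it. This form has signature $(4,1)$ and its conjugate is positive definite.
\item The vectors fixed by $T_1$ and $T_2$ form a negative line.
\end{enumerate}
\end{lemma}

\begin{pf}
The residue $c(1-s_{ij})$ has eigenvalues $0$ and $3/5$, which gives (1). So the representation factors through the Hecke algebra of $\fS_6$ with parameter $q=-\zeta$. It depends holomorphically on $c$, so its character is that of the Specht module $(3,3)$. The Hecke algebra is semisimple since $q$ has order $10>6$. Hence the representation is this Specht module, studied by Jones, \cite{Jo}. It is irreducible and defined over $\bz[q]=\cO$.

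In the seminormal basis, indexed by standard tableaux, there is a diagonal invariant Hermitian form defined over $K$, \cite{We}. If two tableaux differ by the exchange of consecutive entries at axial distance $d$, the ratio of the corresponding diagonal entries has the sign of
$$
\sin((d-1)\pi c)\,\sin((d+1)\pi c).
$$
Four of the five tableaux are connected by exchanges with $d=2$. The last one, with first row $123$, is attached to them by an exchange with $d=3$. It spans the fixed line of $T_1$ and $T_2$. For $c=3/10$ the sign is positive when $d=2$ and negative when $d=3$. For the conjugate, $c$ is replaced with $1/10$ and both signs are positive. Scaling the form gives (2) and (3).
\end{pf}

From now on, $\bb^4$ is the ball of negative lines in $R$. By the proof of Corollary \ref{all}, we can identify it with the earlier ball in such a way that $PU(\Lambda_R)$ is commensurable with $\Gamma$.

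\section{The period map on a threefold}
\label{threefold}

\subsection{The threefold}

Give the points $x_1,\ldots,x_5$ weight $\mu_k=3/10$ and the point $x_6$ weight $\mu_6=1/2$. A {\em cluster} is a maximal set of coinciding points. A configuration is {\em stable} if each cluster has total weight $<1$. So the nontrivial clusters allowed are pairs, and triples not containing $x_6$. No set of points has weight exactly $1$, and the moduli space $Q$ of stable configurations is compact.

\begin{thm}
\label{DM}
{\em (P. Deligne, G. Mostow, \cite{DM}, \cite{Mo}).} The periods of $\prod(u-x_k)^{-\mu_k}du$ identify $Q/\fS_5$ with $\bb^3/\Delta$, where $\Delta\subset PU(3,1)$ is a cocompact lattice. The map $\bb^3\to Q/\fS_5$ is an orbifold covering over $\mathcal M_{0,6}/\fS_5$. It ramifies with order $5$ along each of the two boundary divisors.
\end{thm}

Call {\em walls} the totally geodesic hypersurfaces of $\bb^3$ lying over the boundary. A wall is {\em special} if it lies over $x_i=x_6$. Call {\em axes} the complex geodesics lying over triple collisions.

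A loop around a wall projects to a conjugate of $T_1^5$ or $T_1^{10}$. By Lemma \ref{jones}, $[\Psi]$ therefore lifts to a single valued map $F$ on the complement of the walls. It is equivariant for a homomorphism $\rho:\Delta\to PU(\Lambda_R)$.

\subsection{Critical points}

\begin{prop}
\label{kernel}
$F$ extends to a holomorphic map $\bb^3\to\bp(R)$. Let $p\in\bb^3$.
\begin{enumerate}
\item If $p$ lies on no axis and no special wall, $dF_p$ is injective.
\item If $p$ lies on a special wall and on no axis, $\ker dF_p$ is the normal line of this wall.
\item If $p$ lies on an axis, $\ker dF_p$ is contained in the tangent line of this axis, and $F(p)\in\bb^4$.
\end{enumerate}
\end{prop}

\begin{pf}
Let $p$ lie over $x^0\in\bc^6$. Take a slice for $PGL_2$ through $x^0$ by fixing the barycenters of three clusters. On this slice, $\Psi$ lifts to a single valued function near $p$, outside the walls.

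{\em Pairs only.} Use as coordinates on the slice the remaining barycenters $y$, and the difference $t_a$ for each pair $a$. By Theorem \ref{DM}, coordinates at $p$ are given by $y$ and the $w_a$, where
$$
t_a^{2/5}=w_a\ \text{ if }6\notin a,\qquad t_a^{2/5}=w_a^2\ \text{ if }6\in a .
$$
The residues $c(1-s_a)$ commute and their eigenvalues differ by no nonzero integer. So, up to a constant matrix,
$$
\Phi=G\prod_at_a^{\,c(1-s_a)},
$$
with $G$ holomorphic and $G(x^0)=1$. By uniqueness, $G$ is equivariant under the $s_a$.

For a set $I$ of pairs, consider the subspace of $R$ where $s_a=-1$ exactly when $a\in I$. By equivariance, the component of $G^{-1}P$ in it has the form $g_I(y,t^2)\prod_{a\in I}t_a$. Hence
$$
\Psi=\sum_Ig_I(y,t^2)\prod_{a\in I}t_a^{2/5}.
$$
This is holomorphic in $(y,w)$, and equals $P(x^0)\neq0$ at $p$. Lemma \ref{dunkl} gives, at $p$,
$$
\partial_yg_\emptyset=-\tfrac15\,\partial_yP,\qquad g_{\{a\}}=-\tfrac12\,\partial_{t_a}P .
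$$
These vectors and $P(x^0)$ are independent, since $[P]$ is an immersion on the slice. So $\ker dF_p$ is spanned by $\partial/\partial w_a$ if some pair $a$ contains $6$, and is zero otherwise. This proves (1) and (2).

{\em A triple.} By the first case and Hartogs' theorem, $\Psi$ is holomorphic near $p$. Consider a ray $x^0+ru$ in the slice, which separates the points within each cluster and fixes all barycenters. Along it, up to a constant matrix,
$$
\Phi=G(r)\,r^A,\qquad G(0)=1 ,
$$
where $A$ is the sum of the $c(1-s_{ij})$ over pairs inside clusters. Indeed, $R$ is the sum of a trivial and two standard representations of the group $\fS_3$ of the triple. So the eigenvalues of $A$ lie in $\{0,\frac35,\frac9{10},\frac32\}$, and differ by no nonzero integer.

The component of $\Psi$ for the eigenvalue $0$ tends to $P(x^0)$, which is nonzero. So $\Psi(p)\neq0$ and $F$ extends. The vector $\Psi(p)$ is fixed by the half twists of the triple, so it is negative by Lemma \ref{jones}.

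Let $u'$ be the part of $u$ which moves the triple. By equivariance, the component of $dP(u)$ for the eigenvalue $9/10$ is $dP(u')$. It is nonzero: if the triple is $123$ and $x^0_5\neq x^0_6$, test it on $(x_1-x_2)(x_3-x_4)(x_5-x_6)$, and relabel in the other cases. By Lemma \ref{dunkl}, the corresponding component of $\Psi$ is asymptotic to a nonzero multiple of $r^{1/10}$. So, if $z(r)\to p$ is a lift of the ray,
\begin{equation}
\label{slow}
\mathrm{dist}(F(z(r)),F(p))\neq O(r^{1/5}).
\end{equation}

On the other hand, the periods along arcs inside a cluster of weight $\mu$ are $O(r^{1-\mu})$, and those along cycles avoiding the clusters are holomorphic in $r$. They provide coordinates at $p$ adapted to the local monodromy (\cite{DM}, section 9). Hence the coordinates of $z(r)$ normal to the axis are $O(r^{1/10})$, and the coordinate along the axis is $O(r^{1/5})$. By (\ref{slow}), $dF_p$ cannot vanish on the normal plane of the axis.

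The reflections of the triple act irreducibly on that plane and trivially on the axis. They preserve $\ker dF_p$. So this kernel lies in the tangent line of the axis.
\end{pf}

\subsection{The image lies in the ball}

\begin{prop}
\label{inside}
$F(\bb^3)\subset\bb^4$.
\end{prop}

\begin{pf}
Let $Z\subset Q$ be the compact set over which $F$ takes values outside $\bb^4$. It contains no triple collision, by Proposition \ref{kernel}. We go up through the other strata of $Q$.

{\em Two or three pairs.} On configurations with pairs only, $[\Psi]$ is symmetric under $\fS_6$. So it suffices to treat the curve $x_1=x_2$, $x_3=x_4$, parametrized by $x_5$. There $\Psi=\Phi_+^{-1}P$, where $\Phi_+$ solves the restricted system on the plane of vectors fixed by $s_{12}$ and $s_{34}$. At $x_5=x_1$, $x_3$, $x_6$, the residues have eigenvalues
$$
(0,\tfrac9{10}),\qquad(0,\tfrac9{10}),\qquad(0,\tfrac35),
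$$
and $P$ spans their kernels. The map $[P]$ is an isomorphism from the curve onto the projective line of this plane.

By Lemma \ref{dunkl}, $[\Psi]$ is locally injective away from the three points, and has exponents $\frac1{10}$, $\frac1{10}$, $\frac25$ at them. So it is a Schwarz triangle map. The sum of the exponents is $<1$. Hence its values, vertices included, lie in a round disc, and its monodromy is an irreducible group preserving that disc.

Such a group preserves only one Hermitian form up to scale. The form of Lemma \ref{jones} is invariant, and negative at the vertex $x_5=x_1$. So the disc consists of negative lines.

{\em One pair, then no pair.} These strata are copies of $\mathcal M_{0,5}$ and $\mathcal M_{0,6}$, affine varieties of dimension $\geq2$. Let $S$ be one of them, and suppose that $Z$ avoids its boundary. Then $Z\cap S$ is compact.

Through every point of $\bp(R)\setminus\bb^4$ passes a hyperplane which misses $\bb^4$. Taking preimages, we see that through every point of $Z\cap S$ passes a germ of analytic set of positive dimension contained in $Z\cap S$. So a strictly plurisubharmonic function on $S$ has no maximum on $Z\cap S$. Therefore $Z\cap S$ is empty.
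\end{pf}

\section{Proof of Theorem \ref{immersion}}
\label{proof2}

\subsection{A congruence}

Put $x_6$ at infinity. Then $\Delta$ is the projective image of the reduced Burau representation of the braid group on five strands, at a primitive tenth root of unity $t$, \cite{McM}. Explicitly, the $i$-th generator acts on $\cO^5$ by the block $\left(\begin{smallmatrix}1-t&t\\1&0\end{smallmatrix}\right)$ in positions $i$, $i+1$. It fixes $\mathbf 1=(1,\ldots,1)$, and the reduced representation is $\Lambda'=\cO^5/\cO\mathbf 1$.

The invariant Hermitian form on $\Lambda'$ is defined over $K$. Its conjugate is definite, since it corresponds to the weights $(9,9,9,9,9,5)/10$, whose sum is $5$, \cite{DM}. Hence $\Delta$ has finite index in the lattice $PU(\Lambda')$.

\begin{lemma}
\label{mod2}
There is a set of $\cO$-linear forms $\xi:\Lambda'\to\cO$, dense in the complex dual of $\Lambda'\otimes_\cO\bc$, none of which vanishes on the polar vector of any special wall.
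\end{lemma}

\begin{pf}
The linear form $\lambda(x)=\sum t^{k-1}x_k$ on $\cO^5$ is invariant. As $t^5=-1$ and $1-t$ is a unit,
$$
\lambda(\mathbf 1)=\frac{2}{1-t}\in2\cO .
$$
So $\lambda$ induces an invariant form $\Lambda'\to\cO/2\cO$.

The reflection in a wall over $x_5=x_6$ is given by the full twist on the first four strands. It acts by $t^4\neq1$ on a hyperplane, and it fixes the class $n$ of $(0,0,0,0,1)$. Thus the polar vectors of special walls are, up to scale, the translates of $n$. On all of them, $\lambda$ takes the value $t^4\not\equiv0$ modulo $2$.

Take all $\xi$ congruent to $\lambda$ modulo $2$. They form a coset of $2\,\mathrm{Hom}(\Lambda',\cO)$, which is dense because $\cO$ is dense in $\bc$.
\end{pf}

\subsection{The surface}

Choose $\xi$ as in Lemma \ref{mod2}, in such a way that $\ker\xi$ defines a ball $\bb'\cong\bb^2$ in $\bb^3$ which crosses some special wall transversally. This is an open condition on $\xi$.

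We claim that $F$ is an immersion on $\bb'$. If $\bb'$ were tangent to the normal line of a special wall, $\ker\xi$ would contain the polar vector of that wall, which is excluded.

If $\bb'$ were tangent to an axis, it would contain it. An axis over $x_1=x_2=x_3$ covers this whole curve of $Q/\fS_5$, so it has a point where also $x_4=x_6$. The reflection in the special wall through that point commutes with the reflections of the triple. So the axis is normal to this wall, and we are back to the excluded case. The claim now follows from Proposition \ref{kernel}.

Since $\ker\xi$ is defined over $K$, its stabilizer in $\Delta$ acts cocompactly on $\bb'$. Choose a torsion free subgroup $\Delta'$ of finite index in this stabilizer such that $\rho(\Delta')$ lies in $\Gamma''=\Gamma'\cap PU(\Lambda_R)$. By Proposition \ref{inside}, $F$ induces a holomorphic immersion
$$
X=\bb'/\Delta'\longrightarrow Y'=\bb^4/\Gamma''
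$$
between compact manifolds.

Suppose its image is totally geodesic. Then $F$ maps $\bb'$ to a ball $\bb^2\subset\bb^4$ by a local biholomorphism. The pulled back metric is $\Delta'$-invariant, hence complete. So this map is a covering, hence a biholomorphism, hence an isometry.

Pick a point $p$ where $\bb'$ crosses a special wall transversally, and which lies on no axis. By the Schwarz lemma, $dF_p$ does not increase lengths. By Proposition \ref{kernel}, it kills the normal line of the wall. So it strictly shortens every vector which is not tangent to the wall. Some of these vectors are tangent to $\bb'$, a contradiction. This proves Theorem \ref{immersion}.

\noindent{\sl Mathematics Subject Classification.} 22E40, 32Q45, 14G35, 11F55.

\noindent{\sl Key words and phrases.} Complex hyperbolic lattice, large group, fibration, theta function, holomorphic immersion, rigidity

\end{document}
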